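\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pp}{{}^{\mathfrak{p}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title[Perverse $=$ Hodge for SYZ fibrations]{Perverse $=$ Hodge for SYZ fibrations of hyper-K\"ahler manifolds}
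\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shen and Yin proved that the perverse numbers of a holomorphic Lagrangian fibration on a projective hyper-K\"ahler manifold are its Hodge numbers. We extend this identity to maps which are not holomorphic: it holds for the SYZ torus fibration of every maximal projective degeneration, whose base is a real polyhedron. We also prove a decomposition theorem for this map, and show that its perverse filtration is opposite to the Hodge filtration. The perverse filtration of every holomorphic Lagrangian fibration arises in this way. The main geometric input is the construction of orbifold Kulikov models for all projective degenerations of hyper-K\"ahler manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Perverse numbers}
All varieties are complex. Let $M$ be a projective irreducible holomorphic symplectic variety of dimension $2n$. Consider a continuous map $f: M \to B$ onto a compact polyhedron of real dimension $2n$, such that $Rf_*\BQ$ is constructible. The middle perverse $t$-structure on $B$ gives an increasing filtration $P_\bullet$ of $H^*(M,\BQ)$, recalled in Section~\ref{sec:poly}. The \emph{perverse numbers} of $f$ are
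\[
\pp h^{i,j}(f) = \dim \Gr^P_i H^{i+j}(M,\BQ).
\]

\begin{thm}[Shen--Yin \cite{SY}]\label{thm:SY}
If $\pi: M\to B$ is a holomorphic Lagrangian fibration, then $\pp h^{i,j}(\pi) = h^{i,j}(M)$.
\end{thm}

This theorem has been extended to certain singular symplectic varieties \cite{FSY,Ti,Xi}. Schnell \cite{Sch} lifted it to a symmetry between complexes of coherent sheaves on the base, for K\"ahler total spaces which need not be compact. In all these works the map is holomorphic, and the decomposition theorem is an input. Our aim is to prove the identity for a natural class of non-holomorphic torus fibrations, where the decomposition theorem becomes part of the conclusion.

\subsection{SYZ fibrations}
Let $(C,0)$ be a nonsingular pointed curve with local parameter $t$; we shrink $C$ freely. A \emph{degeneration} is a smooth projective family $\CM^*\to C\setminus\{0\}$ of irreducible holomorphic symplectic varieties $M_t$ of dimension $2n$. After a base change the monodromy is unipotent, with logarithm $N$. The degeneration is \emph{maximal} if $N^2\neq 0$ on $H^2(M_t,\BQ)$.

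Following Kontsevich--Soibelman \cite{KoSo}, the SYZ fibration of a maximal degeneration is the retraction onto the dual complex of a minimal model; see also \cite{NXY}. We use its topological form, which is defined by means of a \emph{Kulikov model}. This is an orbifold semistable model on which the symplectic form extends to a nondegenerate logarithmic form (Definition~\ref{def:kulikov}). Such models always exist.

\begin{thm}\label{thm:kulikov}
Every degeneration, maximal or not, admits a Kulikov model after a finite base change.
\end{thm}

For $K3$ surfaces this follows from the theorem of Kulikov and Persson--Pinkham, and the case of finite monodromy is due to Koll\'ar--Laza--Sacc\`a--Voisin \cite{KLSV}. Kulikov models are an orbifold version of the good degenerations of Nagai \cite{Nag}, whose existence is a hypothesis in \cite{Nag,Ha}. They need not be projective.

A Kulikov model of a maximal degeneration has a dual complex $\Delta$ of real dimension $2n$, and gives a continuous map
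\[
\rho: M_t \to \Delta
\]
whose general fiber is a real torus of dimension $2n$. We call it the \emph{SYZ fibration}; see Section~\ref{sec:syz}. It is far from being holomorphic. Its fibers change along walls of real codimension one, and have real dimension up to $4n$. The following is our main result.

\begin{thm}[``Perverse $=$ Hodge'' for SYZ fibrations]\label{thm:main}
Let $\rho: M_t\to\Delta$ be the SYZ fibration of any Kulikov model of a maximal degeneration. Then
\[
\pp h^{i,j}(\rho) = h^{i,j}(M_t)
\]
for all $i,j$. More precisely,
\begin{enumerate}
\item[(a)] there are perverse sheaves $\CP_i$ on $\Delta$, with $\CP_0=\BQ_\Delta[n]$, such that
\[
R\rho_*\BQ[n]\simeq \bigoplus_{i=0}^{2n}\CP_i[-i];
\]
\item[(b)] we have $P_i = W^{\lim}_{2i}=W^{\lim}_{2i+1}$, where $W^{\lim}$ is the monodromy weight filtration;
\item[(c)] for $0<|t|\ll 1$, the perverse filtration is opposite to the Hodge filtration of $M_t$. Hence there are canonical isomorphisms
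\[
\Gr^P_iH^{i+j}(M_t,\BC)\simeq H^j(M_t,\Omega^i_{M_t}).
\]
\end{enumerate}
\end{thm}

\subsection{Comparison with the holomorphic case}
SYZ fibrations exist for all rational isotropic classes, which need not be nef or even of type $(1,1)$. They account for the perverse filtrations of all holomorphic Lagrangian fibrations.

\begin{thm}\label{thm:compare}
Let $0\ne\beta\in H^2(M,\BQ)$ be isotropic for the Beauville--Bogomolov form.
\begin{enumerate}
\item[(a)] There are a maximal degeneration and a diffeomorphism $M\simeq M_t$ for which the SYZ fibration $\rho: M\to \Delta$ satisfies $\rho^*H^2(\Delta,\BQ)=\BQ\beta$.
\item[(b)] If $\beta$ is the pullback of an ample class by a holomorphic Lagrangian fibration $\pi: M\to B$, then $\pi$ and $\rho$ define the same perverse filtration on $H^*(M,\BQ)$.
\end{enumerate}
\end{thm}

Thus Theorems~\ref{thm:main} and~\ref{thm:compare} contain Theorem~\ref{thm:SY}. Our proofs use neither Theorem~\ref{thm:SY} nor the Looijenga--Lunts--Verbitsky algebra.

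The closest earlier result is that of Harder--Li--Shen--Yin \cite{HLSY}, who identified the perverse filtration of $\pi$ with the weight filtration of a suitable maximal degeneration. Their argument is representation-theoretic and does not involve the map $\rho$. Gross \cite{Gr} proposed that the Leray filtration of an SYZ fibration should be the weight filtration. Hodge numbers have been computed from sheaves on polyhedra for simple toric degenerations \cite{GS} and for smooth tropical limits \cite{IKMZ}. We impose no such condition on the strata, and use the perverse filtration in place of the Leray filtration. We do not know whether the identity holds for an arbitrary real Lagrangian torus fibration on $M$; we treat only those which come from degenerations.

\subsection{Idea of the proof}
The stalks of $R\rho_*\BC$ are the logarithmic de Rham cohomology groups of the strata $S$ of the central fiber. The graded pieces of the Hodge filtration on $R\rho_*\BC$ are shifted perverse sheaves as soon as the logarithmic forms on every $S$ have no cohomology above degree $\frac12\dim S$. We deduce this vanishing from the symplectic form, adapting an argument of Harder \cite{Ha}. The weight filtration then splits the Hodge filtration on $R\rho_*\BC$.

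For Theorem~\ref{thm:kulikov}, we start from a minimal dlt model. Transversally to its strata, it is a Poisson deformation of a symplectic singularity which depends on $t$ alone. Namikawa's theory \cite{Na3,Na4} gives local simultaneous resolutions. We then use classes in $H^2(M_t,\BQ)$ to construct global small modifications which remove the transversal singularities.

\section{Perverse filtrations of real fibrations}

\subsection{Perverse sheaves on polyhedra}\label{sec:poly}
Let $\Delta$ be a finite regular cell complex whose cells are simplices. We consider complexes of sheaves which are constructible with respect to the open cells $\iota_c: c\hookrightarrow \Delta$. There are two middle perversities,
\[
\mathfrak p(c)=\lfloor -\tfrac12\dim c\rfloor \qquad\text{and}\qquad \mathfrak p(c)=\lceil -\tfrac12\dim c\rceil .
\]
Each defines a $t$-structure \cite[\S2.1]{BBD}. These are unchanged by subdivision, and agree with the usual one on complex constructible sheaves \cite[Chapter X]{KS}. We call $\CE$ \emph{perverse} if it lies in both hearts, that is, if for all $c$
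\begin{equation}\label{eq:perv}
\CH^k(\iota_c^*\CE)=0 \ \text{ for } k>-\tfrac12\dim c,\qquad
\CH^k(\iota_c^!\CE)=0 \ \text{ for } k<-\tfrac12\dim c .
\end{equation}
This is the self-dual condition of Kashiwara \cite{Ka}. For $f:M\to\Delta$ as in the introduction and either choice of $\mathfrak p$, we set
\[
P_iH^d(M,\BQ)=\mathrm{Im}\left\{H^{d-n}\big(\Delta,\pp\tau_{\le i}(Rf_*\BQ[n])\big)\to H^d(M,\BQ)\right\}.
\]
By Theorem~\ref{thm:main}(a), the choice will not matter.

A constructible complex $\CE$ is represented by a diagram of complexes $\CE_c$, with compatible maps $\CE_c\to\CE_{c'}$ whenever $c$ is a face of $c'$. In these terms
\begin{align}
R\Gamma(\Delta,\CE)&=\mathrm{Tot}\Big[\bigoplus_{\dim c=0}\CE_c\to\bigoplus_{\dim c=1}\CE_c\to\cdots\Big],\label{eq:global}\\
\iota_c^!\CE&=\mathrm{Tot}\Big[\CE_c\to\bigoplus_{c'>c,\ \dim c'=\dim c+1}\CE_{c'}\to\cdots\Big].\label{eq:costalk}
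\end{align}

\subsection{Kulikov models and SYZ fibrations}\label{sec:syz}
A \emph{model} of a degeneration is a normal algebraic space $\CM$, proper and flat over $C$, which extends $\CM^*$. We write $M_0$ for its central fiber.

\begin{defn}\label{def:kulikov}
A model is a \emph{Kulikov model} if the following hold.
\begin{enumerate}
\item[(i)] Each point of $M_0$ has an analytic neighborhood $U/G$, where $U\subset \BC^{2n+1}$ is open and $t=x_0\cdots x_r$ is a product of coordinates. The divisors $x_i=0$ lie over distinct components of $M_0$. The finite group $G$ acts on $x_0,\dots,x_r$ by characters whose sum is a faithful representation.
\item[(ii)] Some relative symplectic form $\sigma$ on $\CM^*$ extends to a nondegenerate section of the orbifold vector bundle $\Omega^2_{\CM/C}(\log M_0)$.
\end{enumerate}
\end{defn}

The \emph{strata} of $M_0$ are the connected components of the intersections of its irreducible components. They are compact Moishezon orbifolds. A stratum $S$ which lies on exactly $r+1$ components has dimension $2n-r$, and corresponds to a closed $r$-simplex $\Delta_S$ of the dual complex $\Delta$. The smaller strata form a normal crossing divisor $\partial S\subset S$.

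By (i), the groups $G$ act freely on the real oriented blow-up of the divisors $x_i=0$. So the real oriented blow-up of $\CM$ is a manifold with corners. Let $M^{\log}$ be its part over $|t|=0$, $\arg t=0$, and let $S^{\log}\subset M^{\log}$ be the preimage of $S$. The direct image of $\BQ$ under $M^{\log}\to M_0$ is the complex of nearby cycles $\psi$. The space
\[
\bigcup_S\, S^{\log}\times \Delta_S\ \subset\ M^{\log}\times\Delta
\]
is A'Campo's model of the nearby fiber. It is homeomorphic to $M_t$, as one sees by choosing collars of the faces of the manifold with corners \cite{AC,FP}. We define $\rho:M_t\to\Delta$ to be its second projection.

The fiber of $\rho$ over an interior point of $\Delta_S$ is $S^{\log}$, which is a $2n$-torus if $S$ is a point. The complex $R\rho_*\BQ$ is represented by the diagram
\begin{equation}\label{eq:diagram}
\Delta_S\mapsto R\Gamma(S^{\log},\BQ)=R\Gamma(S,\psi|_S).
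\end{equation}

The monodromy acts trivially on the sheaves $\CH^a(\psi)$, which vanish for $a>\dim \Delta$. Hence $N^{\dim\Delta+1}=0$. On the other hand, the map
\begin{equation}\label{eq:verb}
\mathrm{Sym}^nH^2(M_t,\BQ)\to H^{2n}(M_t,\BQ)
\end{equation}
is injective by a theorem of Verbitsky; see \cite{Bo}. So a maximal degeneration has $N^{2n}\ne0$ and $\dim\Delta=2n$. In particular, some stratum is a point.

\subsection{An example}
The map $\rho$ is defined for any semistable model, but the identity of Theorem~\ref{thm:main} does not follow from the limit Hodge structure being of Hodge--Tate type. Take a semistable model of the fourth power of the Tate curve, with $\Delta$ a real $4$-torus, and blow up a section. The limit is still of Hodge--Tate type, and $h^{0,2}=6$. However, $R\rho_*\BQ[2]$ acquires a perverse skyscraper summand at a vertex, so that $\pp h^{0,2}(\rho)\ge b_2(\Delta)+1=7$.

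\section{Hyper-K\"ahler degenerations}\label{sec:kul}

In this section we prove Theorem~\ref{thm:kulikov}. We use the standard properties of dlt pairs and their strata from \cite[\S4.2]{Ko}.

\subsection{Minimal models}
Fix a relative symplectic form $\sigma$ on $\CM^*$. We call a model \emph{admissible} if each point of $M_0$ has an \'etale neighborhood $X/G$, where $X$ is a normal affine variety and $G$ is a finite group, such that:
\begin{enumerate}
\item[(A1)] $t=x_0\cdots x_r$, where the functions $x_i$ define prime divisors lying over distinct components of $M_0$, and $G$ acts on them as in Definition~\ref{def:kulikov};
\item[(A2)] the pair $(X,\mathrm{div}(t))$ is dlt;
\item[(A3)] $\sigma$ is regular and nondegenerate at the generic points of $\mathrm{div}(t)$.
\end{enumerate}
We call $X$ a \emph{chart}. It is nonsingular where $t\neq0$, and has rational Gorenstein singularities. When working at a point $x\in X$ with $t(x)=0$, we may assume that $G$ fixes $x$ and that all $x_i$ vanish at $x$.

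On the locus where $(x_0,\dots,x_r):X\to\BA^{r+1}$ is smooth, $\sigma$ is a nondegenerate relative logarithmic form by (A3) and Hartogs' theorem. So an admissible model is a Kulikov model if these maps are smooth.

\begin{lem}\label{lem:adm}
After a finite base change, and for a suitable $\sigma$, an admissible model exists.
\end{lem}

\begin{proof}
Choose a projective semistable model. By \cite{St}, we can take $\sigma$ to be a relative logarithmic form on it which generates $F^2$ of the canonical extension of $H^2$. Since \eqref{eq:verb} is injective, $\sigma^n$ generates $F^{2n}$ of the canonical extension of $H^{2n}$. Thus $\sigma^n$ is a relative canonical form which is not divisible by $t$.

By \cite{Fu}, the minimal model program over $C$ ends with a $\BQ$-factorial model $\CM$ such that $M_0$ is reduced, $(\CM,M_0)$ is dlt, and $K_\CM\sim_{\BQ}0$. The divisor of $\sigma^n$ on $\CM$ is then a multiple of $M_0$, hence zero. This gives (A3). At a point of $M_0$, the components generate a finite subgroup of the local class group. We let $X$ be the associated abelian cover. It is \'etale in codimension one and over the generic points of all strata, so it satisfies (A1) and (A2).
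\end{proof}

Admissibility is preserved by two operations. The first is a base change $t=s^m$. The new charts are obtained by adjoining roots $x_i'=x_i^{1/m}$, with $s=x_0'\cdots x_r'$.

The second is a modification given on the charts by
\begin{equation}\label{eq:proj}
X'=\Proj\bigoplus_{k\ge0}\CO_X(kL)\to X,
\end{equation}
where $L$ is a $G$-invariant Weil divisor. The algebra is finitely generated by \cite{BCHM}. The map \eqref{eq:proj} is small and makes $L$ a $\BQ$-Cartier divisor. It is unchanged if we replace $L$ by a positive multiple or add a $\BQ$-Cartier divisor. It is an isomorphism over the nonsingular locus, which contains the generic points of all strata. So $(X',\mathrm{div}(t))$ is again dlt.

\subsection{Poisson deformations}
We need the following known facts.

\begin{enumerate}
\item[(F1)] Let $x\in X$ be a rational singularity, and let $E$ be the fiber over $x$ of a projective resolution. Then $H^1(E,\BQ)=0$. The Picard groups of the resolution over the henselian, analytic, and complete local rings at $x$ are all equal to $H^2(E,\BZ)$. This follows from the exponential sequence and Artin approximation \cite{Ar1}. In particular, these three local rings have the same class group $\Cl(X,x)$.
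\item[(F2)] A closed $1$-form on the nonsingular locus of a klt variety extends to a resolution \cite{GKKP}. By (F1), it has a holomorphic primitive near every point of the variety.
\item[(F3)] A variety with rational Gorenstein singularities and a symplectic form on its nonsingular locus is a symplectic variety \cite{Na1}. If it is terminal, its singular locus has codimension at least $4$ \cite{Na2}.
\item[(F4)] Let $Z$ be an affine symplectic variety, and $Y\to Z$ a $\BQ$-factorial terminalization. Their Poisson deformation functors have hulls $R_Z$ and $R_Y$, which are regular of the same dimension. Contraction induces a finite, hence surjective, map $\Spec R_Y\to\Spec R_Z$ \cite[Theorem 5.1 and its proof]{Na4}.
\item[(F5)] Let $U$ be a holomorphic symplectic manifold with $H^1(U,\CO)=0$. A symplectic deformation of $U$ over an Artinian local ring $A$ is trivial if the class of its form in $H^2(U,\BC)\otimes A$ is constant. Indeed, lifts over a small extension differ by classes in $H^1(U,\Omega^1_{\mathrm{closed}})$, and this group injects into $H^2(U,\BC)$; see \cite{KV}.
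\end{enumerate}

The next lemma is a variant of \cite[\S2]{Na4}.

\begin{lem}\label{lem:prorep}
In \textup{(F4)}, the ring $R_Z$ prorepresents the Poisson deformation functor of $Z$.
\end{lem}

\begin{proof}
By Schlessinger's criterion, we must lift infinitesimal Poisson automorphisms over small extensions. After taking logarithms and using induction on the length, it suffices to extend each Poisson vector field on $Z$ to every infinitesimal Poisson deformation $Z_A$.

Such a vector field corresponds to a closed $1$-form $\alpha$ on $Z_\reg$, which has a class in $H^1(Z,\BC)$ by (F2). Embed $Z_A$ in an affine space. The de Rham complex of the formal completion computes $H^*(Z,\BC)$ \cite{Har}, so this class is represented by a closed $1$-form $\alpha_A$ on $Z_A$. Then $\alpha-\alpha_A|_Z=dh$ for a regular function $h$ on $Z_\reg$, hence on $Z$. Lift $h$ to a function $h_A$ on $Z_A$. The closed form $\alpha_A+dh_A$ defines the required vector field.
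\end{proof}

\begin{lem}\label{lem:jac}
Consider a flat formal deformation of a normal singularity $(Z,z)$ over a power series ring $A$. Assume that its relative Jacobian ideal contains a nonzero element of $A$, and that the deformation is trivial over every $A/\mathfrak m_A^k$. Then $Z$ is nonsingular at $z$.
\end{lem}

\begin{proof}
The relative Jacobian ideal is a Fitting ideal of the module of differentials. Over $A/\mathfrak m_A^k$ it is therefore generated by the Jacobian ideal of $Z$. If $z$ is a singular point, it meets $A/\mathfrak m_A^k$ in zero, which is impossible for large $k$.
\end{proof}

\subsection{Local simultaneous resolutions}

\begin{prop}\label{prop:local}
Let $x$ be a point of a chart $X$ with $t(x)=0$. After a finite base change and passing to an \'etale neighborhood of $x$, there are functions $y_1,\dots,y_k$ vanishing at $x$ with the following properties.
\begin{enumerate}
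\item[(a)] The map $g=(x_0,\dots,x_r,y_1,\dots,y_k):X\to T=\BA^{r+1+k}$ is flat, and is smooth where $t\ne0$. The form $\sigma$ makes $Z=g^{-1}(0)$ a symplectic variety.
\item[(b)] There is a small projective modification $\widetilde X\to X$, which is an isomorphism where $t\neq 0$, such that $\widetilde X\to T$ is smooth. The form $\sigma$ is symplectic on its fibers, and the fiber $Y$ over $0$ is a resolution of $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: choice of the $y_j$.}
The form $\sigma$ defines a Poisson bracket on the fibers of $t$. By (A3) and normality, all brackets among regular functions and the $\log x_i$ are regular on $X$. Evaluation at $x$ gives a skew form on
\[
\langle \log x_1,\dots,\log x_r\rangle\oplus\mathfrak m_x/\mathfrak m_x^2 .
\]
We claim that the first summand meets the kernel of this form trivially.

The stratum $S=\{x_0=\dots=x_r=0\}$ is normal, klt, and Gorenstein by adjunction. Along $S_\reg$ the map $(x_0,\dots,x_r)$ is smooth. For $1\le i\le r$, consider the logarithmic vector field $\xi_i=x_i\partial_{x_i}-x_0\partial_{x_0}$ along $S_\reg$. The contraction $\iota_{\xi_i}\sigma$ is a residue of $\sigma$, hence is closed along $S_\reg$. By (F2), near $x$ it equals $du$, where $u=\sum_j a_j\log x_j+h$ with constants $a_j$ and a holomorphic function $h$. Extend $h$ from $S$ to $X$. Then $\{u,\log x_j\}=\pm\delta_{ij}$ on $S_\reg$ for $1\le j\le r$, and so also at $x$. This proves the claim.

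We can therefore choose $y_1,\dots,y_k\in\mathfrak m_x$ such that, for
\[
(u_a)=(\log x_1,\dots,\log x_r,y_1,\dots,y_k),
\]
the matrix $(\{u_a,u_b\})$ is invertible at $x$. Shrink $X$ so that it is invertible everywhere, with inverse $(c^{ab})$.

\smallskip
\emph{Step 2: the family $g$.}
There are unique $\CO_X$-linear combinations $v_a$ of the Hamiltonian vector fields of the $u_b$ such that $v_a(u_b)=\delta_{ab}$. They lift the vector fields
\begin{equation}\label{eq:fields}
x_i\partial_{x_i}-x_0\partial_{x_0},\qquad \partial_{y_j}
\end{equation}
on $T$. In particular, $g$ is smooth where $t\ne 0$. The flows of the lifts of the $\partial_{y_j}$ show that $S$ is analytically locally $Z\times\BC^k$. Hence $Z$ has rational Gorenstein singularities and the expected dimension, and $g$ is flat near $x$. The Dirac bracket
\[
\{f,h\}'=\{f,h\}-\sum_{a,b}\{f,u_a\}\,c^{ab}\,\{u_b,h\}
\]
is $\CO_T$-linear. On the smooth locus of $g$, it is the bracket of the restriction of $\sigma$ to the fibers, which is symplectic. With (F3), this proves (a).

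Thus $g$ is a Poisson deformation of $Z$, classified by a homomorphism $\varphi:R_Z\to\widehat\CO_{T,0}$. Where $t\neq0$, the form $\iota_{v_a}\sigma$ vanishes on the fibers of $g$. So does the Lie derivative $d\iota_{v_a}\sigma$ of $\sigma$, and therefore $v_a$ preserves the Dirac bracket. By Lemma~\ref{lem:prorep}, the image of $\varphi$ is annihilated by the vector fields \eqref{eq:fields}. This means that
\[
\varphi(R_Z)\subset\BC[[t]].
\]
The formal deformation $g$ is therefore pulled back from a formal Poisson deformation of $Z$ over $\BC[[t]]$.

\smallskip
\emph{Step 3: a formal modification.}
Choose a resolution $\widetilde Z\to Z$. By (F1), after replacing $X$ by an \'etale neighborhood, every analytic line bundle on $\widetilde Z$ near the fiber over $x$ is algebraic. Run the minimal model program over $Z$ to obtain a $\BQ$-factorial terminalization $Y\to Z$. Then every analytic reflexive sheaf of rank one on $Y$, defined near the fiber over $x$, is algebraic near that fiber. In particular, it is $\BQ$-Cartier there.

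By (F4), the arc $\varphi$ lifts to $\Spec R_Y$ after a finite base change. This does not change $Z$, and we keep the notation for the new chart. Let $R$ be the complete local ring at $x$ of the deformation of $Z$ over $\BC[[t]]$, so that
\[
\widehat\CO_{X,x}\simeq R\,\widehat\otimes_{\BC[[t]]}\,\widehat\CO_{T,0}.
\]
By faithful flatness, $R[1/t]$ is regular, and the Jacobian ideal of $R$ over $\BC[[t]]$ contains a power of $t$.

We have $H^1(Y,\CO)=H^2(Y,\CO)=0$. So an ample line bundle on $Y$ extends to the lifted deformation, and Grothendieck's existence theorem gives a projective birational morphism $\CY\to\Spec R$. Here $\CY$ is flat over $\BC[[t]]$, with special fiber $Y\times_Z\Spec\widehat\CO_{Z,x}$. It is normal and Gorenstein, and the trivialization of $\omega_Y$ lifts to $\CY$. Hence $\CY\to\Spec R$ is crepant. It is thus an isomorphism over the regular scheme $\Spec R[1/t]$. In particular, the relative Jacobian ideal of $\CY$ also contains a power of $t$.

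\smallskip
\emph{Step 4: $Y$ is nonsingular over $x$.}
We follow the argument of \cite[Theorem 17]{Na3}. Let $V$ be a small Stein neighborhood of $x$ in $Z$, with preimage $Y_V$. The space $Y_V$ is Cohen--Macaulay, and nonsingular in codimension $3$ by (F3). So $H^1(\CO)$ and $H^2(\CO)$ vanish on $(Y_V)_\reg$, and $H^2((Y_V)_\reg,\BC)$ is spanned by Chern classes of line bundles. These extend to coherent reflexive sheaves on $Y_V$ \cite{Si}, which are $\BQ$-Cartier near the fiber over $x$ by Step 3.

Let $y$ be a point of this fiber, and $U$ a small Stein neighborhood of $y$. It follows that the restriction
\[
H^2((Y_V)_\reg,\BC)\to H^2(U_\reg,\BC)
\]
is zero. As $H^1(U_\reg,\CO)=0$, (F5) shows that our deformation of $Y$ is trivial on $U_\reg$ to every finite order. By normality it is trivial on $U$ to every finite order. So $Y$ is nonsingular at $y$ by Lemma~\ref{lem:jac}.

\smallskip
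\emph{Step 5: algebraization.}
The pullback of $\CY$ to $\Spec\widehat\CO_{X,x}$ is flat over $\widehat\CO_{T,0}$ with regular closed fiber. Each divisor $x_i=0$ on it is regular and connected, and is not exceptional. So this pullback is a small modification. It is therefore of the form \eqref{eq:proj} for a divisor class $L$ on $\Spec\widehat\CO_{X,x}$, not necessarily $G$-invariant. By (F1), the class $L$ is defined on an \'etale neighborhood of $x$. The corresponding modification $\widetilde X$ is smooth over $T$ after shrinking $X$. The form $\sigma$ is a nondegenerate logarithmic form on $\widetilde X$ by Hartogs' theorem. It is symplectic on the fibers over $T$ since $(\{u_a,u_b\})$ is invertible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kulikov}}
The resolutions $\widetilde X$ involve choices, and need not glue. We use them only to study the local class groups.

Let $\CM$ be admissible. Smoothness of $\widetilde X\to\BA^{r+1}$ is preserved by base change, and $M_0$ is compact. So after one base change, the charts are covered by open sets which have small resolutions smooth over $\BA^{r+1}$. For a point $x$ of a chart with $t(x)=0$, let $\Phi_x$ be the Milnor fiber of $t$ at $x$, and let $E\subset\widetilde X$ be the fiber over $x$. Proper base change for nearby cycles gives
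\[
H^*(\Phi_x,\BQ)\simeq H^*(E\times (S^1)^r,\BQ).
\]
By (F1), the group $H^1(\Phi_x,\BQ)$ is spanned by the classes $d\log x_i/2\pi\sqrt{-1}$. Moreover, since $\widetilde X\to X$ is small, the first Chern class induces an isomorphism
\begin{equation}\label{eq:class}
\Cl(X,x)\otimes\BQ\xrightarrow{\ \sim\ } H^2(\Phi_x,\BQ)\big/\big(H^1(\Phi_x,\BQ)\cup H^1(\Phi_x,\BQ)\big).
\end{equation}
These maps are the stalks of a morphism of sheaves on $\{t=0\}$.

Call $\xi\in H^2(M_t,\BQ)$ \emph{locally decomposable} if its pullback to every $\Phi_x$ is a sum of products of classes of degree one. This property is preserved by base changes and by the modifications \eqref{eq:proj}, since the new Milnor fibers map to the old ones.

Let $\xi$ be arbitrary. Through \eqref{eq:class}, it defines on each chart a $G$-invariant section of the sheaf of local class groups tensored with $\BQ$. These sections agree on overlaps. Represent positive multiples of them locally by $G$-invariant Weil divisors $L$. The modifications \eqref{eq:proj} then glue to a proper modification $\CM'\to\CM$, which is an isomorphism over $\CM^*$. It is an algebraic space by \cite{Ar2}, and it is admissible. As $L$ has become $\BQ$-Cartier, $\xi$ is locally decomposable on $\CM'$. We repeat this for each member of a basis of $H^2(M_t,\BQ)$, making a base change before each step. The result is an admissible model on which all classes are locally decomposable.

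We claim that it is a Kulikov model. We must show that $(x_0,\dots,x_r)$ is smooth at each point $x$ of a chart with $t(x)=0$. This can be checked after a further base change, so we apply Proposition~\ref{prop:local} at $x$. The relative class of $\sigma$ on $\widetilde X\to T$ defines a germ of holomorphic map
\[
(T,0)\to H^2(E,\BC).
\]
Its value at a point $\tau$ with $t(\tau)\ne0$ is given by integrating $\sigma$ over $2$-cycles in $g^{-1}(\tau)\cap\Phi_x$. On $\Phi_x$, the class of $\sigma$ is a linear combination of the forms $d\log x_i\wedge d\log x_j$, which vanish on $g^{-1}(\tau)$. So this map is identically zero.

By (F5), the deformation of $Y_V$ given by $\widetilde X\to T$ is trivial to every finite order, where $V$ is a small Stein neighborhood of $x$ in $Z$. Since $Z$ has rational singularities, the deformation $g$ of $V$ is recovered from it by taking global functions, and is also trivial to every finite order. By Lemma~\ref{lem:jac}, $Z$ is nonsingular at $x$. Hence $g$ is smooth at $x$, and so is $(x_0,\dots,x_r)$. \qed

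\section{``Perverse \texorpdfstring{$=$}{=} Hodge'' and applications}

We now fix a Kulikov model of a maximal degeneration, and write
\[
\Omega^p=\Omega^p_{\CM/C}(\log M_0).
\]
Sheaves on the strata and their cohomology are understood in the orbifold sense. The strata satisfy Serre duality. They also have Hodge decompositions, since they are dominated by projective manifolds of the same dimension.

\subsection{The logarithmic de Rham complex}
For a stratum $S$, let $K_S$ be the complex of global sections of the Godement resolution of $\Omega^\bullet\otimes\CO_S$. By the logarithmic Poincar\'e lemma \cite{St} and \eqref{eq:diagram}, the diagram $K:\Delta_S\mapsto K_S$ represents $R\rho_*\BC$. It carries the Hodge filtration $F$, and the filtration $W'$ by the number of logarithmic poles.

If $D_0$ is a component containing $S$, then $\Omega^\bullet|_{D_0}=\Omega^\bullet_{D_0}(\log\partial D_0)$. Taking residues gives
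\[
\Gr^{W'}_a(\Omega^\bullet\otimes\CO_S)\simeq\bigoplus_{J}\Omega^\bullet_{S\cap D_J}[-a].
\]
Here $J$ runs over the sets of $a$ components other than $D_0$, and $D_J$ is their intersection. As in \cite[\S3.1]{D2}, the filtration $W'$ is quasi-isomorphic to the canonical truncation of $\psi|_S\otimes\BC$, and $(K_S,W',F)$ is a mixed Hodge complex. Let $W=\mathrm{Dec}\,W'$ be the d\'ecalage, which is a filtration of the diagram $K$. By \cite[8.1.9]{D3}, we have the following.
\begin{enumerate}
\item[(H1)] $H^d(K_S)$ has a mixed Hodge structure with weights at least $d$. It is compatible with cup product, as both filtrations are multiplicative.
\item[(H2)] $H^d(F^pK_S)=F^pH^d(K_S)$ and $H^d(W_wK_S)=W_wH^d(K_S)$. In particular, $\Gr_F^pH^{p+q}(K_S)=H^q(S,\Omega^p|_S)$.
\end{enumerate}

By \eqref{eq:global} and \cite[8.1.15]{D3}, $R\Gamma(\Delta,K)$ is again a mixed Hodge complex. So $H^*(\Delta,K)=H^*(M_t,\BC)$ has a mixed Hodge structure, and the restrictions to $H^*(K_S)$ are morphisms. The Mayer--Vietoris resolution of $\CO_{M_0}$ gives
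\[
\Gr_F^pH^{p+q}(\Delta,K)=H^q(M_0,\Omega^p|_{M_0}).
\]
These spaces have dimension at least $h^{p,q}(M_t)$ by semicontinuity, and their dimensions add up to the Betti numbers. Therefore
\begin{equation}\label{eq:hodge}
\dim \Gr_F^pH^{p+q}(\Delta,K)=h^{p,q}(M_t).
\end{equation}

\subsection{Cohomology of the fibers}
We write $I^{p,p'}$ for Deligne's splitting of a mixed Hodge structure. It is functorial and compatible with tensor products. The following lemma is essentially due to Harder \cite{Ha}.

\begin{lem}\label{lem:HT}
Let $H$ be a finite-dimensional algebra in mixed Hodge structures. Assume that $\sigma\in I^{2,2}$ induces isomorphisms $\sigma^k:\Gr_F^{n-k}H\to\Gr_F^{n+k}H$ for all $k\ge0$. Then $H$ is of Hodge--Tate type.
\end{lem}

\begin{proof}
Let $H_m=\bigoplus_{p-p'=m}I^{p,p'}$, and assume $H_m\neq0$. Multiplication by $\sigma$ preserves $H_m$. So the average of $p$ on $H_m$, weighted by dimension, is $n$. The same holds for $H_{-m}$, and by Hodge symmetry the average of $p'$ on $H_m$ is also $n$. Hence $m=0$.
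\end{proof}

\begin{prop}\label{prop:van}
For every stratum $S$, the mixed Hodge structure on $H^*(K_S)$ is of Hodge--Tate type, and
\[
H^q(S,\Omega^p|_S)=0\qquad\text{for all } p \text{ and all } q>\tfrac12\dim S.
\]
\end{prop}

\begin{proof}
By \eqref{eq:hodge}, the class of $\sigma$ spans $F^2H^2(\Delta,K)$, so it lies in a single $I^{2,p'}$. Its restriction to a zero-dimensional stratum is a nonzero class in the second cohomology of a torus, which is of type $(2,2)$. Hence $\sigma\in I^{2,2}$, and the same holds for its image in each $H^2(K_S)$.

Since $\sigma$ is nondegenerate, $\sigma^k:\Omega^{n-k}\to\Omega^{n+k}$ is an isomorphism. By (H2) and Lemma~\ref{lem:HT}, $H^*(K_S)$ is of Hodge--Tate type. Thus $H^q(S,\Omega^p|_S)$ is the part of weight $2p$ in $H^{p+q}(K_S)$, which vanishes for $q>p$ by (H1). Using $\Omega^p\simeq\Omega^{2n-p}$, we get
\begin{equation}\label{eq:range}
H^q(S,\Omega^p|_S)\ne0\quad\Longrightarrow\quad q\le p\le 2n-q.
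\end{equation}

Let $\dim S=2n-r$, and put $\CE^a=\Omega^a_S(\log\partial S)$. The residue sequence
\begin{equation}\label{eq:res}
0\to\CE^1\to\Omega^1|_S\to\CO_S^{\oplus r}\to0
\end{equation}
gives a filtration of $\Omega^p|_S$ whose graded pieces are sums of copies of $\CE^{p},\dots,\CE^{p-r}$. The first piece is the subbundle $\CE^p$, and the last is the quotient $\CE^{p-r}$.

We claim that $H^q(S,\CE^a)=0$ for $q>a$. By induction on $a$, we have $H^{q-1}(S,\Omega^a|_S/\CE^a)=0$. Also $H^q(S,\Omega^a|_S)=0$ by \eqref{eq:range}, and the claim follows.

Now let $q_0$ be the largest integer such that $H^{q_0}(S,\CE^a)\ne0$ for some $a$, and fix such an $a$. Then no $\Omega^p|_S$ has cohomology above degree $q_0$, and the map
\[
H^{q_0}(S,\Omega^{a+r}|_S)\to H^{q_0}(S,\CE^a)
\]
is surjective. So $a+r\le 2n-q_0$ by \eqref{eq:range}, while $q_0\le a$ by the claim. Hence $2q_0\le 2n-r$.
\end{proof}

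\begin{prop}\label{prop:perv}
The complex $\Gr_F^pK[n+p]$ is a perverse sheaf on $\Delta$.
\end{prop}

\begin{proof}
Let $c$ be the interior of $\Delta_S$, so that $\frac12\dim S-n=-\frac12\dim c$. The stalk on $c$ is $R\Gamma(S,\Omega^p|_S)[n]$. So the first condition in \eqref{eq:perv} is Proposition~\ref{prop:van}.

By \eqref{eq:costalk} and the Mayer--Vietoris resolution of $\CO_{\partial S}$, applying $\iota_c^!$ gives
\[
R\Gamma\big(S,\Omega^p|_S(-\partial S)\big)[n].
\]
By \eqref{eq:res}, the form $\sigma^n$ trivializes $\omega_S(\partial S)$. Hence $H^q(S,\Omega^p|_S(-\partial S))$ is Serre dual to $H^{\dim S-q}(S,\Omega^{2n-p}|_S)$, which vanishes for $q<\frac12\dim S$. This is the second condition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By (H2) and the Hodge--Tate property in Proposition~\ref{prop:van}, the maps
\[
W_{2p}K\to W_{2p+1}K,\qquad W_{2p}K\oplus F^{p+1}K\to K
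\]
are quasi-isomorphisms on every stalk. In particular, $W_{2p}K\simeq K/F^{p+1}K$. By Proposition~\ref{prop:perv}, the complex $W_{2p}K[n]$ lies in perverse degrees at most $p$, and $F^{p+1}K[n]$ lies in perverse degrees greater than $p$. Therefore
\begin{equation}\label{eq:trunc}
\pp\tau_{\le p}(K[n])=W_{2p}K[n]
\end{equation}
is a direct summand of $K[n]$, with complement $F^{p+1}K[n]$. Taking cohomology, we find
\begin{equation}\label{eq:opp}
H^d(\Delta,K)=P_pH^d\oplus F^{p+1}H^d.
\end{equation}
Together with \eqref{eq:hodge}, this gives $\pp h^{i,j}(\rho)=h^{i,j}(M_t)$.

The vanishing of the connecting maps in the truncation triangles can be tested over $\BC$. So we also obtain the decomposition in (a), with $\CP_p\otimes\BC\simeq\Gr_F^pK[n+p]$. By \eqref{eq:range} with $p=0$, the natural map $\BQ_\Delta[n]\to\CP_0$ is an isomorphism.

We next prove (b). Let $\mu$ be the monodromy automorphism of $\psi$. Since $\mu-1$ is zero on cohomology sheaves, it lowers the canonical truncation filtration by one step in the filtered derived category. Hence it maps $W_{2p}K$ to $W_{2p-1}K\simeq W_{2p-2}K$. By \eqref{eq:trunc}, we get
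\begin{equation}\label{eq:N}
NP_p\subset P_{p-1}.
\end{equation}

As in \cite{St}, $(H^*(M_0,\Omega^\bullet|_{M_0}),F)$ is the fiber at $0$ of the canonical extension with its Hodge filtration. Thus $F$ is the limit Hodge filtration. Since $N^2\ne0$ on $H^2$ and $h^{2,0}=1$, the class $\sigma$ lies in $I^{2,2}$ for the limit mixed Hodge structure $(W^{\lim},F)$. By Lemma~\ref{lem:HT}, this structure is of Hodge--Tate type, as was first shown in \cite{So}. So the filtrations $P_\bullet$ and $W^{\lim}_{2\bullet}$ of $H^d$ have graded pieces of the same dimensions.

Let $a$ and $a+m$ be the smallest and largest indices of the nonzero pieces. By \eqref{eq:N}, the image of $N^m$ lies in $P_a$, and its kernel contains $P_{a+m-1}$. These inclusions are equalities for $W^{\lim}_{2\bullet}$, hence for $P_\bullet$ by counting dimensions. Passing to $\mathrm{Ker}\,N^m/\mathrm{Im}\,N^m$ and arguing by induction on $m$, we obtain (b).

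Finally, the subspaces $P_p$ are monodromy invariant, so they define subbundles of the canonical extension. By \eqref{eq:opp}, $P_p$ is complementary to the Hodge subbundle $F^{p+1}$ at $t=0$, and hence for small $t$. This proves (c). \qed

\subsection{Proof of Theorem~\ref{thm:compare}}
For (a), we use the construction of \cite{So,HLSY}. The space $\beta^\perp/\BQ\beta$ has signature $(2,b_2(M)-4)$, so there is a primitive integral class $h\in\beta^\perp$ of positive square. By the surjectivity of the period map and the projectivity criterion, $\pm h$ is ample on a deformation of $M$. By the global Torelli theorem \cite[Theorem 1.10]{Ma}, the corresponding component of the moduli space of polarized varieties is Zariski open in an arithmetic quotient of the period domain of $h^\perp$.

The line $\BQ\beta\subset h^\perp$ defines a zero-dimensional cusp of this quotient. Take a general curve transversal to a toroidal boundary divisor over this cusp. After a finite base change, it gives a maximal degeneration and a parallel transport diffeomorphism $M\simeq M_t$ such that $W^{\lim}_0H^2=\BQ\beta$. By Theorems~\ref{thm:kulikov} and~\ref{thm:main}, we have
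\[
\rho^*H^2(\Delta,\BQ)=P_0H^2=W^{\lim}_0H^2=\BQ\beta .
\]

For (b), consider the bigraded algebra
\[
A=\bigoplus_{i,j}A^{i,j},\qquad A^{i,j}=\Gr^{W^{\lim}}_{2i}H^{i+j}(M,\BC).
\]
The operator $N:A^{i,j}\to A^{i-1,j+1}$ and the grading by $i-j$ extend uniquely to an $\mathfrak{sl}_2$-action. The product $A\otimes A\to A$ commutes with these two operators, hence with the whole action. So the Weyl element is an algebra automorphism exchanging $A^{i,j}$ and $A^{j,i}$. It sends $\sigma\in A^{2,0}$ to a nonzero multiple of $\beta\in A^{0,2}$. The isomorphisms $\sigma^k:A^{n-k,i}\to A^{n+k,i}$ thus become isomorphisms
\begin{equation}\label{eq:HL}
\beta^k:\Gr^P_iH^{i+n-k}(M,\BC)\xrightarrow{\ \sim\ }\Gr^P_iH^{i+n+k}(M,\BC),
\end{equation}
where $P$ is the perverse filtration of $\rho$.

The perverse filtration of $\pi$ is also preserved by $\beta$ and satisfies \eqref{eq:HL}, by the hard Lefschetz theorem for perverse cohomology groups \cite{dCM}. In both cases, the filtration whose $j$-th step is $\bigoplus_d P_{d-j}H^d$ is therefore the weight filtration of the nilpotent operator $\beta\cup(-)$, indexed decreasingly and centered at $n$. This filtration is unique, so the two perverse filtrations coincide. \qed

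\end{document}
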